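\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\tf}{\tilde f}
\newcommand{\tX}{\tilde X}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Local rigidity of finite index subgroups]{Local rigidity of finite index subgroups of mapping class groups acting on a character variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping class group of a surface of genus $g$ acts on the twisted $\SU(2)$ character variety, a closed manifold of dimension $6g-6$. We show that, for every $g\ge3$, every subgroup of finite index acts locally rigidly: each sufficiently small smooth perturbation of its action is smoothly conjugate to that action. The proof is a KAM scheme whose linearized equation is solved from the commutation of powers of Dehn twists.
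\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary component. Its mapping class group $\Mod(\Sigma)$ acts on the twisted character variety
$$M=\Big\{(A_1,B_1,\dots,A_g,B_g)\in \SU(2)^{2g}:\ \prod_i[A_i,B_i]=-1\Big\}\Big/\SU(2).$$
This is a closed symplectic manifold of dimension $6g-6$, namely the moduli space of stable bundles of rank two with fixed odd determinant \cite{NS}. Suppose that we keep only a subgroup of finite index and perturb its generators smoothly, respecting the relations. Do we just get the old action in new coordinates? There are two reasons to ask.

The first comes from the rigidity theory of group actions. The theorems of Katok and Spatzier \cite{KS} and of Fisher and Margulis \cite{FiM} concern algebraic actions on homogeneous spaces, and rest on uniform hyperbolicity in some directions or on property (T). The KAM approach, used by Moser \cite{Mo} for commuting circle maps and developed by Damjanovi\'c and Katok \cite{DK}, also reaches parabolic actions \cite{DFS}. There the linearized equation is solved by harmonic analysis on the homogeneous space. Actions of automorphism groups on representation varieties are natural examples outside this framework, and their local rigidity is among the problems raised in Fisher's survey \cite{Fi1}.

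The second comes from mapping class groups. Rigidity need not descend to subgroups of finite index. For instance, a cocompact triangle group is locally rigid in $\mathrm{PSL}_2(\mathbb R)$, while its surface subgroups are not. For $\Mod(\Sigma)$ the difference is serious, because the usual computations of first cohomology use the braid and lantern relations between Dehn twists. A subgroup of finite index may contain only high powers of twists, and by a theorem of Koberda \cite{Ko} sufficiently high powers of finitely many twists satisfy no relations beyond commutation.

We show that commutation is strong enough.

\begin{theorem}\label{ThmMain}
Let $g\ge3$, let $\Gamma$ be any subgroup of finite index in $\Mod(\Sigma)$, and let $\alpha$ be its action on $M$. There are $r\in\mathbb N$ and $\epsilon>0$ such that every $C^\infty$ action $\beta$ of $\Gamma$ on $M$ with $d_r(\alpha,\beta)<\epsilon$ is $C^\infty$-conjugate to $\alpha$. The conjugacy tends to the identity in $C^1$ as $d_r(\alpha,\beta)\to0$. Moreover, $H^1(\Gamma,\mathrm{Vect}^\infty(M))=0$.
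\end{theorem}

Here $d_r$ is the $C^r$ distance on a fixed finite set of generators. The action $\beta$ is not assumed to preserve a symplectic form or a measure. The proof gives no explicit value of $r$, and does not cover genus two or other compact groups.

A power of a Dehn twist acts as an integrable twist map. It has a dense set of resonances and is far from rigid by itself. In the linearized equation, commutation with other twists removes the resonant terms, in the spirit of \cite{Mo,DK}, and the shear absorbs the zeroth Fourier coefficient. This yields a first order perturbation of the trace function of each nonseparating curve. The main point is that commutation forces these perturbed traces, after a unique reparametrization, to satisfy the identity $\tr A\tr B=\tr AB+\tr A^{-1}B$ again. They then come from a vector field, which solves the linearized equation. To pass through singular sets we use moderate and negligible families, in the style of Colombeau \cite{Co}. The outcome is an estimate weaker than the tame splittings of \cite{Ha,Fi2}, but sufficient for the iteration.

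The dynamics of mapping class groups on character varieties has been studied from other directions. Goldman \cite{Go3} proved ergodicity for $\SU(2)$, and the passage from Dehn twists to twist flows is central to his proof and to that of Goldman and Xia \cite{GX}. Andersen and Villemoes \cite{AV} proved that the first cohomology of the full mapping class group vanishes with coefficients in the algebraic functions on the $\mathrm{SL}_2(\mathbb C)$ character variety. Godfard \cite{Gd} proved rigidity of the $\SU(2)$ quantum representations at prime levels for $g\ge7$. These works concern the unperturbed action or linear representations. Our Lemma \ref{LemTangent} is related to Luo's description of characters by simple curves \cite{Lu} and to Santharoubane's study of the skein relation for curves meeting once \cite{Sa}. We prove it directly.

\section{Preliminaries}

Throughout, $K=\SU(2)$ is the group of unit quaternions, with imaginary units $\mathbf i,\mathbf j,\mathbf k$. A representation in $K$ is irreducible when its image is not abelian. For $l\ge1$ the product of commutators $\mu:K^{2l}\to K$ is onto, has connected fibres \cite[Theorem 7.2]{AMM}, and is a submersion at irreducible tuples \cite{Go1}. Thus $M$ is a compact connected analytic submanifold of codimension $3$ in the manifold $\cX$ of conjugacy classes of irreducible representations $\rho$ of $\pi_1\Sigma$. We write $hw$ for the push-forward of a function or vector field $w$ by a mapping class $h$, and $\|\cdot\|_s$ for the $C^s$ norm. Constants implied by $\ll_s$ depend only on $s$ and on data fixed with $\Gamma$.

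Fix a finite presentation of $\Gamma$. A \emph{cochain} $c$ assigns a smooth vector field on $M$ to each generator. It extends to words by the rule $c(hh')=c(h)+hc(h')$, and $\partial c$ is the list of its values on the relators. A vector field $u$ defines the cochain $\partial u(h)=hu-u$. We fix a word for each $h\in\Gamma$, and thereby define $c(h)$.

A \emph{curve} will be an isotopy class of nonseparating simple closed curves. Two curves are \emph{dual} if they meet once. We write $\gamma\perp\delta$ if $\gamma$ and $\delta$ are disjoint and their union does not separate. Put
$$f_\gamma(\rho)=\tr\rho(\gamma)=2\cos\theta_\gamma,\qquad \theta_\gamma\in[0,\pi].$$

We recall the twist flow $\phi^\gamma_t$ \cite{Go2,JW}, a $2\pi$-periodic flow on $\{\rho(\gamma)\ne\pm1\}$. If $\rho(\gamma)=A_1=e^{\theta_\gamma\zeta}$, with $\zeta$ a unit imaginary quaternion, it replaces $B_1$ by $B_1e^{t\zeta}$. Its generator $X_\gamma$ is a fixed multiple of the Hamiltonian field of $\theta_\gamma$. It preserves the conjugacy class of $\rho$ on $\Sigma\setminus\gamma$, and the flows of disjoint curves commute. The Dehn twist $T_\gamma$, with suitable handedness, acts by $\rho\mapsto\phi^\gamma_{\theta_\gamma(\rho)}(\rho)$. Also $hf_\gamma=f_{h\gamma}$ and $hX_\gamma=X_{h\gamma}$. If $a,b$ are dual and $b_\pm=T_a^{\pm1}b$, then
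\begin{equation}\label{EqBasic}
(X_a^2+1)f_b=0,\qquad f_af_b=f_{b_+}+f_{b_-}.
\end{equation}
The set $\{b_+,b_-\}$ does not change when $a$ and $b$ are exchanged.

\begin{lemma}\label{LemSpan}
\begin{enumerate}
\item The differentials of finitely many $f_\gamma$ span $T^*\cX$ at every point. This holds in any genus $\ge1$.
\item The set $U_\gamma=\{df_\gamma\ne0\}\subset M$ consists of the $\rho$ which are irreducible on $\Sigma\setminus\gamma$ and have $\rho(\gamma)\ne\pm1$. There are finitely many curves $\delta\perp\gamma$ such that $f_\gamma$ is a polynomial in the $f_\delta$, and the common kernel of the $df_\delta$ on $U_\gamma$ is $\mathbb RX_\gamma$.
\item If $\gamma\perp\delta$, there is a polynomial $P$ in traces, invariant under both flows, whose zero set has codimension at least $2$ in $M$, such that $df_\gamma$ and $df_\delta$ are independent on $U_{\gamma\delta}=U_\gamma\cap\{P\ne0\}$.
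\end{enumerate}
\end{lemma}

\begin{proof}
Take a disc with $n$ bands whose ends occur in the cyclic order $1,\dots,n,1,\dots,n$. For even $n$ this surface has one boundary component. For odd $n$ it has two, each running once through every band. For any one, two or three bands there is a simple loop running once through each of them and through no other band. The algebra of invariant polynomials is generated by the traces of products of at most three distinct generators (see \cite{GX}). By the identities $\tr AB+\tr A^{-1}B=\tr A\tr B$ and $\tr A^{-1}=\tr A$, one product for each set of generators suffices, in any order and with any exponents $\pm1$. So the traces of our loops generate this algebra. Since $K/\{\pm1\}$ acts freely on irreducible representations, their differentials span the cotangent spaces of the quotient. If $n$ is even or $n\ge5$, none of these loops is homologous mod $2$ to zero or to a boundary component, so none separates. Taking $n=2g$ gives (1).

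Let $\gamma_i$ be disjoint curves with noncentral holonomy and connected complement $\Sigma'$. Consider the Mayer--Vietoris sequence with coefficients in $\mathrm{Ad}\,\rho$,
$$H^0(\Sigma')\to\bigoplus_iH^0(\gamma_i)\to H^1(\Sigma)\to H^1(\Sigma').$$
A generator of $H^0(\gamma_i)$ maps to $X_{\gamma_i}$. If $\rho$ is irreducible on $\Sigma'$, the $X_{\gamma_i}$ are therefore a basis of the kernel of restriction to $\Sigma'$, and the $df_{\gamma_i}$ are independent on $M$.

Now let $\rho(\gamma)=A_1$. If $A_1=\pm1$, then $f_\gamma$ has an extremum. If $\rho$ is reducible on $\Sigma\setminus\gamma$, then $A_1$ and $B_1$ anticommute and the twist flow acts on $\rho$ by conjugation, so again $df_\gamma=0$. This describes $U_\gamma$. As the boundary holonomy is $-1$, the restriction of $\rho$ to $\Sigma\setminus\gamma$ is determined by its restriction to a subsurface of genus $g-1$ with two boundary components, one of which is $\gamma$. The first paragraph with $n=2g-1\ge5$ finishes (2).

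For (3), assume $\rho(\gamma)=A_1$ and $\rho(\delta)=A_2$, and take $P=(4-f_\delta^2)(2-\tr[A_3,B_3])$. Its zeros satisfy $[A_2,B_2]=1$ or $[A_3,B_3]=1$. Each condition defines a set of dimension $4+(6g-9)$ in $\mu^{-1}(-1)$, which has dimension $6g-3$.
\end{proof}

If $a\perp a'$ and both are dual to $b$, a regular neighbourhood of $a\cup b\cup a'$ has connected complement. So $a,b,a'$ extends at either end to a chain of four curves, whose neighbourhood has genus two and one boundary component.

\begin{lemma}\label{LemConn}
Any two curves dual to a curve $a$ are joined by a sequence of moves $b\mapsto T_{a'}^{\pm1}b$, where $a'\perp a$ is dual to $b$. They are also joined by a sequence $b_0\perp b_1\perp\dots\perp b_l$ of curves dual to $a$.
\end{lemma}

\begin{proof}
We use the method of \cite{Pu}. The mapping class group of $\Sigma$ cut along $a$ preserves the moves and is transitive on the curves dual to $a$. The cut surface has genus at least $2$, so this group is generated by twists about the standard nonseparating curves of \cite[\S4.4]{FaM}. An arc joining two adjacent boundary components in that picture meets each of these curves at most once. So there is a $b$ which each generator fixes or changes by one move. This proves the first claim. For the second, extend $a,b,a'$ to a chain $b',a,b,a'$. Then $b'$ is dual to $a$, and $b\perp b'\perp T_{a'}^{\pm1}b$.
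\end{proof}

We turn to the analytic language. A Nash manifold is a semialgebraic analytic submanifold of a Euclidean space, and a Nash map is a semialgebraic analytic map \cite{BCR}. When embedded by traces, $M$ and its open semialgebraic subsets are Nash manifolds. Mapping classes act by Nash maps, and on $U_\gamma$ the function $e^{i\theta_\gamma}$ and the circle action $\phi^\gamma$ are Nash.

A \emph{weight} on a Nash manifold $Y$ is a continuous semialgebraic function $\Lambda\ge1$. We use the \L ojasiewicz inequalities \cite[\S2.6]{BCR} in two forms. A locally bounded semialgebraic function is bounded by a Nash weight. If $P$ is a Nash function, a weight on $\{P\ne0\}$ is bounded by some $\Lambda|P|^{-l}$, with $\Lambda$ a weight on $Y$.

In particular, for a suitable weight $\Lambda$, each $y\in Y$ has a \emph{standard chart}, given by orthogonal projection onto the closed ball of radius $1/\Lambda(y)$ in $T_yY$. The derivatives of this chart and of its inverse, and the maximum of any weight on it, are bounded by weights evaluated at $y$. The same holds for the fibres of a Nash submersion defined on $Y$.

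Fix numbers $\sigma_n\in(0,1]$ indexed by a countable set. A family $w=(w_n)$ of smooth functions on $Y$ is \emph{moderate} if, for each $s$, the derivatives of order at most $s$ of all the $w_n$ are bounded by one weight. It is \emph{negligible}, written $w\approx0$, if it is moderate and
\begin{equation}\label{EqNegl}
\text{for every $\nu<1$ there is a weight $\Lambda$ with }|w_n|\le\Lambda\sigma_n^\nu\text{ for all }n.
\end{equation}
Sections of Nash vector bundles are treated componentwise. A single function is \emph{tempered} if it is moderate as a constant family. We usually omit $n$. Interpolation in standard charts shows that derivatives of a negligible family are negligible. Both classes are stable under multiplication by moderate families, pull-back by Nash maps, and averaging over Nash circle actions.

\begin{lemma}\label{LemDense}
Let $w$ be moderate on $Y$.
\begin{enumerate}
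\item Let $Y\to Y'$ be a Nash submersion and $P$ a Nash function on $Y$ whose zero set is nowhere dense in every fibre. Let each $Y_n$ be a union of fibres. If \eqref{EqNegl} holds on $Y_n\cap\{P\ne0\}$ with weights on $\{P\ne0\}$, then it holds on $Y_n$ with weights on $Y$.
\item If $w\approx0$ on a dense open semialgebraic subset, then $w\approx0$ on $Y$.
\item If the pull-back of $w$ by a surjective Nash map is negligible, so is $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $\nu<1$. The letter $\Lambda$ will denote weights on $Y$, evaluated at the point $y$ considered below. After replacing $P$ by a power, $|Pw_n|$ is bounded on $Y_n$ by a weight times $\sigma_n^\nu$. The ring of Nash functions on $Y$ is Noetherian \cite[\S8.7]{BCR}. So for some $l\ge1$ the $l$-jet of $P$ along the fibres vanishes nowhere, and its norm is at least $1/\Lambda$.

Take $y\in Y_n$ and rescale the standard chart of its fibre to the unit ball. Let $p,q$ be the Taylor polynomials of $P,w_n$ at $y$ of degree $s-1\ge l$. Write $|\cdot|_t$ for the maximum on the ball of radius $t\le1$. By equivalence of norms on polynomials of bounded degree,
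$$|p|_t\ge t^l/\Lambda,\qquad |p|_t\,|q|_t\ll_s|pq|_t\le\Lambda(\sigma_n^\nu+t^s).$$
Hence $|w_n(y)|\le\Lambda t^{-l}(\sigma_n^\nu+t^s)$. With $t=\sigma_n^{1/s}$ this is at most $2\Lambda\sigma_n^{\nu-l/s}$, and $s$ is arbitrary.

(2) The complement lies in the zero set of a polynomial which is nonzero on a dense subset of $Y$. Apply (1) with $Y'$ a point.

(3) The map has a semialgebraic section, which is continuous on a dense open semialgebraic set. Apply (2).
\end{proof}

\section{Preparatory Steps}

Choose $k\ge1$ such that $\tau_\gamma=T_\gamma^k$ lies in $\Gamma$ for every curve $\gamma$. This is possible because $\Gamma$ contains a normal subgroup of finite index in $\Mod(\Sigma)$. Up to Lemma \ref{LemSolve}, $c$ is a moderate family of cochains on $M$ with $\partial c\approx0$. Then $c(hh')\approx c(h)+hc(h')$ for all $h,h'\in\Gamma$. In particular,
\begin{equation}\label{EqComm}
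(\tau_\delta-1)c(\tau_\gamma)\approx(\tau_\gamma-1)c(\tau_\delta)\qquad(\gamma\perp\delta).
\end{equation}
Our aim is to find a moderate vector field $u$ on $M$ with $c\approx\partial u$.

\subsection{The equation of a single twist}

Fix $\gamma$ and drop it from the notation $\tau,\phi,X,\theta$. Let $U\subset U_\gamma$ be open, semialgebraic and $\phi$-invariant. A function on $U$ has a Fourier series $w=\sum w_m$, where $w_m\circ\phi_t=e^{imt}w_m$, and $\tau w_m=e^{-imk\theta}w_m$. A level of $\theta$ is \emph{resonant} for $m\ne0$ if $e^{imk\theta}=1$ on it.

Averaging a Nash metric gives an invariant tempered metric with tempered inverse. From it we get an invariant tempered vector field $Z$ and $1$-form $\omega$ with $Z\theta=1$ and $\omega(X)=1$. Since $\tau=\phi_{k\theta}$, for every vector field $v$ we have
\begin{equation}\label{EqShear}
\tau Z=Z+kX,\qquad \omega(\tau v)=\tau\big(\omega(v)+k\,v\theta\big).
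\end{equation}

\begin{lemma}\label{LemInverse}
There are linear operators $D$, on functions, and $L$, from vector fields to functions, such that on $U$
$$D(\tau-1)w=w-w_0,\qquad L(\tau-1)v=v\theta .$$
They preserve moderate families and negligible families. On a compact set, the $C^s$ norm of the output is bounded by a constant times the $C^{s+3}$ norm of the input on a larger compact set. On $U_{\gamma\delta}$, the operators of each of the two curves can be chosen to commute with the twist about the other.
\end{lemma}

\begin{proof}
Let $\Phi$ be the flow of $Z$. Choose an invariant tempered function $\lambda\ge1$ so large that, for $|t|\le1/\lambda(y)$, the point $\Phi_ty$ stays in the standard chart at $y$ and the derivatives of $\Phi$ are bounded by weights. Let $\chi$ be a smooth function supported in $[-1,1]$ and equal to $1$ near $0$. For $m\neq0$ let $t_m(y)$ be $\theta(y)$ minus the nearest multiple of $2\pi/mk$. Put
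$$E_mw=\chi(mk\lambda t_m)\,w\circ\Phi_{-t_m},\qquad Dw=\sum_{m\ne0}\frac{w_m-E_mw_m}{e^{-imk\theta}-1}.$$
Each numerator vanishes on the resonant levels, where the denominator has simple zeros. By Hadamard's lemma along $\Phi$, the derivatives of order $s$ of the $m$-th term at $y$ are bounded by a weight times
$$\sum_{j\le s+1}|m|^{s+1-j}\max|\nabla^jw_m|,$$
with the maximum over the standard chart. Integrate by parts $s+3-j$ times along the circles. The sum is then bounded by a weight times $m^{-2}$ times the $C^{s+3}$ norm of $w$ on the $\phi$-saturation of the chart. This proves the bounds for $D$.

Since $E_m$ only sees values on resonant levels, it annihilates $(\tau-1)w_m$. This gives the formula for $D$. By \eqref{EqShear} we may take $Lv=D(v\theta)+k^{-1}(\omega(v))_0$.

On $U_{\gamma\delta}$, choose $Z,\omega,\lambda$ invariant under both flows, with $Z\theta_\delta=0$ and $\omega(X_\delta)=0$. Then $T_\delta$ preserves all the data. The same works with $\gamma$ and $\delta$ exchanged.
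\end{proof}

\begin{corollary}\label{CorUnique}
Let a function $w$ and a vector field $v$ be moderate on $U$. If $\tau w\approx w$, then $Xw\approx0$. If $\tau v\approx v$, then $vf_\gamma\approx0$ and $[X,v]\approx0$.
\end{corollary}

\begin{proof}
Applying $D$ gives $w\approx w_0$, and applying $L$ gives $v\theta\approx0$. The functions $vf_\delta$, for $\delta\perp\gamma$, and $\omega(v)$ are then $\tau$-invariant up to negligible families. So $df_\delta$ and $\omega$ are negligible on $[X,v]$. These forms span $T^*U$ by Lemma \ref{LemSpan}(2).
\end{proof}

Call a moderate function \emph{exact} on $U$ if it is $\approx(\tau-1)w'$ with $w'$ moderate on $U$.

\begin{lemma}\label{LemExact}
If $w$ is moderate on $U_\gamma$ and exact on a finite intersection of sets $U_{\gamma\delta}$, then it is exact on $U_\gamma$.
\end{lemma}

\begin{proof}
The intersection is $U_\gamma\cap\{P\ne0\}$, where the zero set of $P$ has codimension at least $2$. This zero set is nowhere dense in each level of $\theta$. Off it, $w_0$ is negligible, and $w_m$ satisfies \eqref{EqNegl} on its resonant levels, uniformly in $m$. Apply Lemma \ref{LemDense}(1) to the submersion $f_\gamma$ and the family indexed by $(n,m)$. It extends both statements to $U_\gamma$. Also $|w_m|\le\Lambda_l|m|^{-l}$ for every $l$, with a weight $\Lambda_l$. Taking a weighted geometric mean of the two bounds, we may insert a factor $m^{-2}$ in \eqref{EqNegl} on the resonant levels. Therefore
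$$w-(\tau-1)Dw=w_0+\sum_{m\ne0}E_mw_m\approx0.\qedhere$$
\end{proof}

\begin{lemma}\label{LemTwist}
There is a moderate vector field $v_\gamma$ on $U_\gamma$ with $c(\tau_\gamma)\approx(\tau_\gamma-1)v_\gamma$.
\end{lemma}

\begin{proof}
Let $\delta$ run over the curves of Lemma \ref{LemSpan}(2). Let $D_\delta,L_\delta$ be the operators of $\delta$ on $U_{\gamma\delta}$, chosen to commute with $\tau$. Applying $L_\delta$ to \eqref{EqComm} gives $c(\tau)\theta_\delta\approx(\tau-1)L_\delta c(\tau_\delta)$. So $c(\tau)f_\delta$ is exact on $U_{\gamma\delta}$. By Lemma \ref{LemExact}, $c(\tau)f_\delta\approx(\tau-1)w_\delta$ with $w_\delta$ moderate on $U_\gamma$.

The invariant metric provides invariant tempered fields $Z_\delta$ such that $v\equiv\sum(vf_\delta)Z_\delta$ modulo $X$ for every $v$. Put $v'=\sum w_\delta Z_\delta$. Since $\tau Z_\delta\equiv Z_\delta$ modulo $X$, there is a moderate $\psi$ with
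$$c(\tau)-(\tau-1)v'\approx\psi X .$$
With $v''=c(\tau_\delta)-(\tau_\delta-1)v'$, equation \eqref{EqComm} becomes
$$\big((\tau_\delta-1)\psi\big)X\approx(\tau-1)v''.$$
Applying $d\theta$ and Corollary \ref{CorUnique} gives $X(v''\theta)\approx0$. Applying $\omega$ and then $X$, and using \eqref{EqShear}, gives $(\tau_\delta-1)X\psi\approx(\tau-1)X\omega(v'')$. Applying $X_\delta D_\delta$ now shows that $X_\delta X\psi$ is exact on $U_{\gamma\delta}$.

Because $f_\gamma$ is a polynomial in the $f_\delta$, the field $X$ is a combination of the $X_\delta$ with $\phi$-invariant Nash coefficients on $\bigcap U_{\gamma\delta}$. So $X^2\psi$ is exact there, and hence on $U_\gamma$. The inverse of $X^2$ on functions of mean zero is a convolution along the circles, and commutes with $\tau$. Thus $\psi-\psi_0\approx(\tau-1)w$ with $w$ moderate. By \eqref{EqShear}, we can take $v_\gamma=v'+wX+k^{-1}\psi_0Z$.
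\end{proof}

\subsection{Persistence of the trace identity}

From now on, a relation $\approx$ with no specified domain is meant on a dense open semialgebraic subset of $M$. By Lemma \ref{LemDense}(2), it then holds on any open semialgebraic set where both sides are moderate.

Put $\eta_\gamma=v_\gamma f_\gamma$. For $h\in\Gamma$, the relation $\tau_{h\gamma}=h\tau_\gamma h^{-1}$ gives $c(\tau_{h\gamma})\approx(\tau_{h\gamma}-1)(hv_\gamma-c(h))$. By Corollary \ref{CorUnique},
\begin{equation}\label{EqEquiv}
h\eta_\gamma-\eta_{h\gamma}\approx c(h)f_{h\gamma}.
\end{equation}

Let $\ve$ be a symbol with $\ve^2=0$, and put
$$\tf_\gamma=f_\gamma+\ve\eta_\gamma,\qquad \tX_\gamma=(1+\ve v_\gamma)X_\gamma(1-\ve v_\gamma)=X_\gamma+\ve[v_\gamma,X_\gamma].$$
We claim that, for $\gamma\perp\delta$,
\begin{equation}\label{EqTilde}
\tX_\gamma\tf_\gamma=0,\qquad \tX_\delta\tf_\gamma\approx0,\qquad[\tX_\gamma,\tX_\delta]\approx0 .
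\end{equation}
The first identity is clear. With $w=v_\gamma-v_\delta$, the other two expressions are $\ve X_\delta(wf_\gamma)$ and $\ve[X_\delta,[X_\gamma,w]]$. By \eqref{EqComm}, $(\tau_\gamma-1)(\tau_\delta-1)w\approx0$ on $U_{\gamma\delta}$. Corollary \ref{CorUnique} for $\gamma$ gives $(\tau_\delta-1)(wf_\gamma)\approx0$ and $(\tau_\delta-1)[X_\gamma,w]\approx0$. The same corollary for $\delta$ proves the claim.

A \emph{correction} subtracts $\varphi_\gamma(f_\gamma)$ from each $\eta_\gamma$, where $\varphi_\gamma$ is moderate on $(-2,2)$, and leaves the $\tX_\gamma$ unchanged. It preserves \eqref{EqTilde}. For dual curves $a,b$, the failure of \eqref{EqBasic} is measured by the functions $H_{ab}$ and $G_{ab}$ in
$$(\tX_a^2+1)\tf_b=\ve H_{ab},\qquad \tf_a\tf_b-\tf_{b_+}-\tf_{b_-}=\ve G_{ab}.$$
We have $H_{ab}=(X_a^2+1)(\eta_b-v_af_b)$. So $H_{ab}$ has no Fourier modes $\pm1$ for $\phi^a$.

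Put $x=f_a$, $y=f_b$, $y_1=X_ay$, and $\Omega=\{|x|<2,\ y^2+y_1^2<4\}\subset\mathbb R^3$.

\begin{lemma}\label{LemLocal}
Up to negligible families, $H_{ab}$ and $G_{ab}$ are moderate functions of $(x,y,y_1)\in\Omega$.
\end{lemma}

\begin{proof}
Assume that the holonomies of $a,b$ are $A=A_1$ and $B=B_1$, and let $\Sigma'$ carry the remaining $g-1$ handles. Let $W\subset M$ be the set where $[A,B]\ne1$ and $\rho$ is irreducible on $\Sigma'$. Then $W\subset U_\gamma$ for $\gamma=a,b,b_\pm$, so both functions are moderate on $W$.

A noncommuting pair is conjugate to exactly one pair $A=e^{\theta\mathbf i}$, $B=\xi+\xi'\mathbf j$ with $0<\theta<\pi$, $\xi\in\mathbb C$ and $\xi'>0$. Here $2\xi=y-\mathbf iy_1$. So $p=(x,y,y_1)$ maps $W$ to $\Omega$, and it has the Nash section
$$s(x,y,y_1)=(A,B,B,A,\mathbf i,\mathbf j,1,\dots,1).$$

Where $[A,B]\ne-1$, the fibre of $p$ is $\mu^{-1}(-[A,B]^{-1})\subset K^{2g-2}$, a compact connected manifold of dimension $6g-9$. Restriction to $\Sigma'$ is a submersion from $W$ to the character variety of $\Sigma'$, which has the same dimension $6g-9$. By Lemma \ref{LemSpan}(1), the Hamiltonian fields of finitely many $f_\delta$, $\delta\subset\Sigma'$, therefore span the tangent spaces of these fibres.

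Let $w$ be either function. Applying $\tX_\delta$ to its definition and using \eqref{EqTilde} gives $X_\delta w\approx0$. So the derivative of $w$ along the fibres is negligible. The fibres are connected and form a bounded semialgebraic family, so their intrinsic diameters are bounded \cite[Chapter 4]{YC}. As they are compact, the maximum of a weight on a fibre is bounded by a weight on the base. Integrating along paths gives $w\approx w\circ s\circ p$.
\end{proof}

Now take $a'\perp a$ dual to $b$. Put $x'=f_{a'}$, $y_2=X_{a'}y$ and $y_3=X_aX_{a'}y$. Conjugate the holonomies of $a$ and $a'$ into $\mathbb C$ at their intersections with $b$. If the two arcs of $b$ have holonomies $\xi_1+\xi_2\mathbf j$ and $\xi_3+\xi_4\mathbf j$, then
\begin{equation}\label{EqTwoFlows}
f_b\circ\phi^a_t\phi^{a'}_{t'}=\operatorname{Re}\big(z_1e^{i(t+t')}+z_2e^{i(t-t')}\big),\qquad z_1=2\xi_1\xi_3,\quad z_2=-2\xi_2\bar\xi_4 .
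\end{equation}
Thus $z_1+z_2=y-iy_1$ and $z_1-z_2=-y_3-iy_2$. Since $\mu$ is onto and $g\ge3$, every representation of a subsurface of genus two with one boundary component extends to a point of $M$. So $(x,x',y,y_1,y_2,y_3)$ takes every value in
$$\Omega'=\{|x|<2,\ |x'|<2,\ |z_1|+|z_2|<2\}.$$
By Lemma \ref{LemDense}(3), a relation $\approx$ between moderate functions on $\Omega'$ holds as soon as its pull-back to $M$ does. On the slice $y_2=y_3=0$ of $\Omega'$, the point $(x,y,y_1)$ ranges over all of $\Omega$. The same is true of $(x',y,y_2)$ on the slice $y_1=y_3=0$.

For a function $F(x,y,y_1)$, with the subscript $j$ denoting $\partial/\partial y_j$, we have
\begin{equation}\label{EqOperator}
(X_{a'}^2+1)F=F-yF_y-y_1F_1+y_2^2F_{yy}+2y_2y_3F_{y1}+y_3^2F_{11}.
\end{equation}
The formula for $X_a^2+1$ on functions of $(x',y,y_2)$ is obtained by exchanging the indices $1$ and $2$.

\begin{lemma}\label{LemModes}
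After a correction, $H_{ab}\approx0$ for all dual curves $a,b$.
\end{lemma}

\begin{proof}
Fix $b$ and take $a,a'$ as above. Write $H_{ab}\approx H(x,y,y_1)$ and $H_{a'b}\approx H'(x',y,y_2)$. Since $[\tX_a,\tX_{a'}]\approx0$,
\begin{equation}\label{EqPDE}
(X_{a'}^2+1)H\approx(X_a^2+1)H'\quad\text{on }\Omega'.
\end{equation}
Correcting $\eta_b$ by $\varphi$ subtracts $\varphi''(y)y_1^2-y\varphi'(y)+\varphi(y)$ from $H$, and likewise for $H'$. Choose $\varphi$ so that afterwards $H'_{22}(0,y,0)=0$ and $H'(0,0,0)=0$.

Differentiate \eqref{EqPDE} twice in $y_3$. By \eqref{EqOperator} we get $H_{11}\approx H'_{22}$. The first slice, with $x'=0$, gives $H_{11}\approx0$ on $\Omega$. The second slice then gives $H'_{22}\approx0$. Next apply $\partial_{y_2}\partial_{y_3}$ and $\partial_{y_2}^2$ to \eqref{EqPDE}. On the right only $H'_{22}$ and its derivatives occur, so $H_{y1}\approx0$ and $H_{yy}\approx0$. Hence $H$ is affine in $(y,y_1)$ up to a negligible family. Its linear part consists of the modes $\pm1$, so $H\approx H(x,0,0)$. In the same way $H'\approx H'(x',0,0)$. Now \eqref{EqPDE} gives $H\approx H'\approx H'(0,0,0)=0$.

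Two functions $\varphi$ which make $H_{ab}$ negligible differ, up to a negligible family, by a constant multiple of $y$. Such a multiple changes no $H_{a'b}$. So a $\varphi$ which works for $a$ works for every $a'\perp a$ dual to $b$. By Lemma \ref{LemConn} it works for all curves dual to $b$.
\end{proof}

\begin{lemma}\label{LemSkein}
There is a correction, unique up to negligible families, after which
\begin{equation}\label{EqSkein}
f_a\eta_b+f_b\eta_a\approx\eta_{b_+}+\eta_{b_-}
\end{equation}
for all dual curves $a,b$. The corrected functions still satisfy \eqref{EqEquiv}.
\end{lemma}

\begin{proof}
Make the correction of Lemma \ref{LemModes}. The curves $b,b_\pm$ are all dual to $a'$, and $\tX_{a'}\tf_a\approx0$. Hence $(X_{a'}^2+1)G_{ab}\approx0$. By \eqref{EqOperator}, $G_{ab}$ is linear in $(y,y_1)$ up to a negligible family. Use $x$, $y$ and $z=f_{b_+}=y\cos\theta_a-y_1\sin\theta_a$ as coordinates on $\Omega$. Exchanging $a$ and $b$ gives a second expression, so
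$$G_{ab}\approx l_1(x)y+l_2(x)z\approx l_3(y)x+l_4(y)z$$
with moderate $l_j$. Differentiating in $z$ shows that $l_2$ is $\approx$ a constant. Putting $y=1$ then shows that $l_1$ is $\approx$ a constant multiple of $x$. As $f_{b_-}=xy-z$, there are bounded families of constants $\kappa(a,b;b')=\kappa(b,a;b')$ with
\begin{equation}\label{EqKappa}
\tf_a\tf_b\approx\sum_{b'=b_\pm}\big(1+\ve\kappa(a,b;b')\big)\tf_{b'} .
\end{equation}

Put $b_{ij}=T_a^iT_{a'}^jb$. By \eqref{EqTwoFlows}, the traces of the four curves $b_{\pm1,\pm1}$ are linearly independent over $\mathbb R$. Expand $\tf_a\tf_{a'}\tf_{b_{00}}$ by \eqref{EqKappa} in the two possible orders, and compare the coefficients of $b_{11}$. Do the same for $\tf_a\tf_{a'}\tf_{b_{10}}$ and the coefficients of $b_{01}$. This gives
\begin{align*}
\kappa(a,b_{00};b_{10})+\kappa(a',b_{10};b_{11})&\approx\kappa(a',b_{00};b_{01})+\kappa(a,b_{01};b_{11}),\\
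\kappa(a,b_{10};b_{00})+\kappa(a',b_{00};b_{01})&\approx\kappa(a',b_{10};b_{11})+\kappa(a,b_{11};b_{01}).
\end{align*}
Their sum says that $\ell_a(b)=\kappa(a,b;T_ab)+\kappa(a,T_ab;b)$ satisfies $\ell_a(b)\approx\ell_a(T_{a'}b)$. By Lemma \ref{LemConn}, $\ell_a(b)\approx\ell_a$ is independent of $b$.

Multiplying each $\tf_\gamma$ by $1+\ve s_\gamma$, with $s_\gamma$ constant, is a correction. It adds $s_a+s_b-s_{b'}$ to $\kappa(a,b;b')$, and so adds $2s_a$ to $\ell_a$. We may thus assume that all $\ell_a\approx0$. For $b'=b_\pm$, the three numbers $\kappa(a,b;b')$, $\kappa(a,b';b)$ and $\kappa(b,b';a)$ now have negligible pairwise sums. So each is negligible, which is \eqref{EqSkein}.

For uniqueness, suppose that functions $\varphi_\gamma(f_\gamma)$ satisfy \eqref{EqSkein}, that is,
$$x\varphi_b(y)+y\varphi_a(x)\approx\varphi_{b_+}(z)+\varphi_{b_-}(xy-z).$$
Applying $\partial_x\partial_z$ gives $\varphi''_{b_-}\approx0$. So $\varphi_\gamma(t)\approx s_\gamma t+s'_\gamma$ for every $\gamma$. Comparing coefficients gives $s'_a\approx0$ and $s_{b_\pm}\approx s_a+s_b$. The pair $a,b_+$ gives $s_b\approx s_a+s_{b_+}$ as well, so $s_a\approx0$.

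Finally, fix $h\in\Gamma$. After the correction, the functions $h\eta_{h^{-1}\gamma}-\eta_\gamma-c(h)f_\gamma$ satisfy \eqref{EqSkein}. By \eqref{EqEquiv} for the original functions, they are $\approx$ moderate functions of $f_\gamma$. By uniqueness they are negligible.
\end{proof}

\subsection{Construction of the vector field}

We use the corrected $\eta_\gamma$ from now on.

\begin{lemma}\label{LemTangent}
There is a moderate section $u$ of $T\cX|_M$ over a dense open semialgebraic set such that $\eta_\gamma\approx uf_\gamma$ for every curve $\gamma$.
\end{lemma}

\begin{proof}
We use only \eqref{EqSkein}. We compute modulo negligible families, and may divide by any Nash function which is nonzero on a dense set.

The surface $\Sigma$ is a thickening of a graph $\Theta$ with two vertices joined by edges $e_1,\dots,e_{2g+1}$, in the same cyclic order at both vertices. Let $(ij)$ be the cycle $e_i^{-1}e_j$. If $q_i\in K$ is the holonomy of $e_i$, then $f_{ij}=2\langle q_i,q_j\rangle$. The cycles $(i,i+1)$ form a chain. For $j\ne i,i+1$, the cycles $(ij)$ and $(i+1,j)$ are dual to $(i,i+1)$ and differ by one twist about it. That twist fixes all other cycles.

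\emph{Step 1.} Take any five edges, and number them $1,\dots,5$ in cyclic order. Their neighbourhood has genus two and one boundary component, so all values of $q_1,\dots,q_5$ occur on $M$. The neighbourhood of the first four edges has two boundary curves, $\delta=e_1e_2^{-1}e_3e_4^{-1}$ and $\delta'=e_1^{-1}e_2e_3^{-1}e_4$. Both are dual to every $(i5)$. Let
$$\tilde F_{l,l'}=\big(\tf_{T_\delta^lT_{\delta'}^{l'}(i5)}\big)_{1\le i\le4}.$$
Its part free of $\ve$ is $(2\langle q_i,Q^lq_5Q'^{\,l'}\rangle)_i$, where $Q,Q'$ are the holonomies of $\delta,\delta'$, suitably oriented. Let $J$ be the matrix of left multiplication by $Q$ in the coordinates $2\langle q_i,\cdot\rangle$. We claim that if $\eta_{ij}=0$ for all $i,j\le4$, then
\begin{equation}\label{EqJ}
\eta_\delta=\eta_{\delta'}=0,\qquad\tilde F_{\pm1,0}=J^{\pm1}\tilde F_{0,0}.
\end{equation}

Write $\tf_\delta=\tilde\lambda+\tilde\lambda^{-1}$ and $\tf_{\delta'}=\tilde\lambda'+\tilde\lambda'^{-1}$. By \eqref{EqSkein}, $\tilde F_{l+1,l'}+\tilde F_{l-1,l'}=\tf_\delta\tilde F_{l,l'}$, and likewise in $l'$. So there are unique vectors $\tilde V_{\pm\pm}$ with
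$$\tilde F_{l,l'}=\sum_{\pm,\pm}\tilde\lambda^{\pm l}\tilde\lambda'^{\pm l'}\tilde V_{\pm\pm}.$$
On the other hand, the chain relation \cite[\S4.4]{FaM} says that $T_\delta T_{\delta'}=(T_{(12)}T_{(23)}T_{(34)})^4$. Change the graph by these twelve twists one at a time, and apply \eqref{EqSkein}. At each step $\eta$ still vanishes on the cycles formed by the first four edges. The vector $(\tf_{i5})_i$ is multiplied by a matrix whose entries are polynomials in the traces of those cycles. As $T_\delta$ and $T_{\delta'}$ fix those cycles, we get
$$\tilde F_{l+1,l'+1}=C\tilde F_{l,l'},$$
where $C$ is independent of $l,l'$ and of $\ve$. Hence $C\tilde V_{\pm\pm}=\tilde\lambda^{\pm1}\tilde\lambda'^{\pm1}\tilde V_{\pm\pm}$.

On a dense open set, $q_1,\dots,q_4$ are a basis, $f_\delta,f_{\delta'}\ne\pm2$ and $f_\delta\ne\pm f_{\delta'}$. On such a set we may also assume that $q_5$ has nonzero components in all four joint complex eigenlines of left multiplication by $Q$ and right multiplication by $Q'$. Then, at $\ve=0$, the four vectors $\tilde V_{\pm\pm}$ are nonzero and the four eigenvalues are distinct. Pairing with the left eigenvectors of $C$ shows that the products $\tilde\lambda^{\pm1}\tilde\lambda'^{\pm1}$ do not involve $\ve$. Neither, then, do $\tilde\lambda$ and $\tilde\lambda'$. So $\tilde V_{\pm\pm}$ lies in an eigenline of $C$, on which $J$ acts by the corresponding $\tilde\lambda^{\pm1}$. This proves \eqref{EqJ}.

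\emph{Step 2.} Suppose in addition that $\eta_{15}=\eta_{25}=\eta_{35}=0$. We show that $\eta_{45}=0$. One of $T_\delta^{\pm1}$ sends $e_5$ to $e_4e_3^{-1}e_2e_1^{-1}e_5$. It sends $(45)$ to $\gamma=e_3^{-1}e_2e_1^{-1}e_5$, which is a boundary curve for the edges $5,1,2,3$. By Step 1 for those edges, $\eta_\gamma=0$. Since $f_\gamma=2\langle q_1\bar q_2q_3,q_5\rangle$, equation \eqref{EqJ} gives $\eta_\gamma=j\,\eta_{45}$, where $j$ is the coefficient of $q_4$ in the expansion of $q_1\bar q_2q_3$ in the basis $q_1,\dots,q_4$. At $(1,\mathbf i,\mathbf j,\mathbf k)$ this coefficient is $-1$. So it is nonzero on a dense set, and $\eta_{45}=0$.

\emph{Step 3.} Return to the whole graph. The $6g-3$ functions $f_{ij}$ with $i\le3$ and $i<j$ are local coordinates on $\cX$ wherever all $\det(q_1,q_2,q_3,q_j)$, $j\ge4$, are nonzero. This holds on a dense open subset of $M$. Define $u$ by $uf_{ij}=\eta_{ij}$ for these pairs, and subtract $uf_\gamma$ from every $\eta_\gamma$. This preserves \eqref{EqSkein}. By Step 2 for the edges $1,2,3,i,j$, the new $\eta$ vanishes on all cycles of $\Theta$.

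By Humphries' theorem \cite[\S4.4]{FaM}, $\Mod(\Sigma)$ is generated by the twists about the cycles $(i,i+1)$ and about the curve $\delta$ of the first four edges. Let $h$ be one of these generators or its inverse. Then $\eta$ vanishes on the cycles of $h\Theta$. For the first kind this follows from \eqref{EqSkein}. For $T_\delta^{\pm1}$ it follows from \eqref{EqJ}, since $T_\delta$ moves only the cycles $(ij)$ with $i\le4<j$. Repeating the argument, $\eta$ vanishes on the cycles of $h\Theta$ for every mapping class $h$, and so on every curve.
\end{proof}

By Lemma \ref{LemSpan} and a partition of unity, there are finitely many smooth vector fields $W_\gamma$, with $W_\gamma$ compactly supported in $U_\gamma$, such that
\begin{equation}\label{EqFrame}
v=\sum_\gamma(vf_\gamma)W_\gamma\quad\text{for every vector field $v$ on $M$.}
\end{equation}

\begin{lemma}\label{LemSolve}
There is a moderate vector field $u'$ on all of $M$ with $c\approx\partial u'$.
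\end{lemma}

\begin{proof}
Let $u$ be given by Lemma \ref{LemTangent}. By \eqref{EqEquiv} and Lemma \ref{LemSpan}(1), $hu-u\approx c(h)$ for $h\in\Gamma$. So the class of $u$ in the normal bundle of $M$ in $\cX$ is $\Gamma$-invariant up to negligible families.

Let $\ell\in\pi_1\Sigma$. By point pushing \cite[\S4.2]{FaM}, some mapping class acts on the fundamental group of the capped surface as conjugation by $\ell$. On $\mu^{-1}(-1)$ it acts as conjugation by $\rho(\ell)^{\pm1}$, followed by multiplication by a fixed character with values $\pm1$. Some even power of it, with exponent $2l>0$, lies in $\Gamma$. This power fixes $M$ pointwise. The normal space at $\rho$ is identified with $\mathfrak{su}(2)$ by $d\mu$, and the power acts on it by $\mathrm{Ad}\,\rho(\ell)^{\pm2l}$. Take $\rho(\ell)=A_1$ and $\rho(\ell)=B_1$. On a dense open set the two resulting rotations have no common nonzero fixed vector. So the normal component of $u$ is negligible.

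Put $u'=\sum\eta_\gamma W_\gamma$. It is moderate on $M$, because $\eta_\gamma$ is moderate on $U_\gamma$. By \eqref{EqFrame}, $u'\approx u$. Hence $c\approx\partial u'$ on a dense open set, and so on $M$ by Lemma \ref{LemDense}(2).
\end{proof}

We now leave families and return to single cochains.

\begin{corollary}\label{CorLinear}
There is a linear map $\cP$ from cochains to vector fields such that $\|\cP c\|_s\ll_s\|c\|_{s+3}$ for all $s$. Moreover, for every $\nu\in(0,1)$ there is an $r_0$ with
\begin{equation}\label{EqLinear}
\|c-\partial\cP c\|_0\ll_\nu\|\partial c\|_0^{\nu}\,\|c\|_{r_0}^{1-\nu}.
\end{equation}
\end{corollary}

\begin{proof}
Let $L_\gamma$ be the operator of Lemma \ref{LemInverse} on $U_\gamma$, and put
$$\cP c=-2\sum_\gamma\sin\theta_\gamma\;L_\gamma\big(c(\tau_\gamma)\big)\,W_\gamma .$$
The first bound follows from that lemma, and \eqref{EqFrame} gives $\cP\partial u=u$.

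Suppose that \eqref{EqLinear} fails for some $\nu$ and every $r_0$. Then there are cochains $c_n$ with $\|c_n\|_n=1$ and $\|c_n-\partial\cP c_n\|_0>n\|\partial c_n\|_0^\nu$. Define $\sigma_n>0$ by $n\sigma_n^\nu=\|c_n-\partial\cP c_n\|_0$. The right side is bounded, so $\sigma_n\le1$ after discarding finitely many $n$. The family $c=(c_n)$ is moderate, and $\|\partial c_n\|_0\le\sigma_n$. Lemma \ref{LemSolve} gives
$$c-\partial\cP c=(1-\partial\cP)(c-\partial u')\approx0 .$$
Weights on $M$ are bounded, so this contradicts the definition of $\sigma_n$.
\end{proof}

\subsection{Inductive lemma}

Fix a Riemannian metric on $M$, and write $\exp v$ for the map $p\mapsto\exp_pv(p)$. An action $\beta$ near $\alpha$ determines a cochain $c$ by $\beta(h)=\exp(c(h))\circ\alpha(h)$ on the generators. Expanding the relators to first order gives, when $\|c\|_1$ is small,
\begin{equation}\label{EqQuad}
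\|\partial c\|_0\ll\|c\|_1^2 .
\end{equation}
If $\|u\|_1$ is small too, then $\Psi=\exp u$ is a diffeomorphism, and the cochain $c'$ of $\Psi\beta\Psi^{-1}$ satisfies
\begin{equation}\label{EqConj}
\|c'-c+\partial u\|_0\ll(\|c\|_1+\|u\|_1)^2,\qquad\|c'\|_s\ll_s1+\|c\|_s+\|u\|_s .
\end{equation}
The first bound is Taylor's formula. The second is the usual tame estimate for compositions and inverses \cite{Ha}. We also use smoothing operators $S_N$, $N\ge1$, on vector fields \cite{Ha}. For $s,l\ge0$ they satisfy
$$\|S_Nv\|_{s+l}\ll_{s,l}N^l\|v\|_s,\qquad\|v-S_Nv\|_0\ll_sN^{-s}\|v\|_s .$$
Fix $r_0\ge4$ for which \eqref{EqLinear} holds with $\nu=0.95$.

\begin{lemma}\label{LemInductive}
There is $\epsilon_0>0$ with the following property. Let $c$ be the cochain of a smooth action $\beta$, with $\|c\|_{r_0}\le\epsilon_0$. Let $N\ge1$ and $u=S_N\cP c$. Then $\Psi=\exp u$ is a diffeomorphism, and for all $s\ge3$ the cochain $c'$ of $\Psi\beta\Psi^{-1}$ satisfies
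\begin{align*}
\|c'\|_0&\ll_s\|c\|_{r_0}^{1.95}+N^{3-s}\|c\|_s,\\
1+\|c'\|_s&\ll_sN^3(1+\|c\|_s).
\end{align*}
\end{lemma}

\begin{proof}
We have $\|u\|_1\ll\|c\|_4$, so \eqref{EqConj} applies. Write
$$c-\partial u=(c-\partial\cP c)+\partial(1-S_N)\cP c .$$
By \eqref{EqLinear} and \eqref{EqQuad}, the first term has $C^0$ norm $\ll\|c\|_{r_0}^{1.95}$. The second has $C^0$ norm $\ll_sN^{3-s}\|c\|_s$. The quadratic error in \eqref{EqConj} is $\ll\|c\|_{r_0}^2$. This gives the first estimate. The second follows from $\|u\|_s\ll_sN^3\|\cP c\|_{s-3}\ll_sN^3\|c\|_s$.
\end{proof}

\section{Proof of Theorem \ref{ThmMain}}

If $\partial c=0$, then \eqref{EqLinear} gives $c=\partial\cP c$. So $H^1(\Gamma,\mathrm{Vect}^\infty(M))=0$.

For the conjugacy we run the standard Nash--Moser iteration. Let $r=80r_0$, let $N_0$ be large, and put $N_{n+1}=N_n^{3/2}$. Start with $\beta_0=\beta$. Given $\beta_n$, with cochain $c_n$, apply Lemma \ref{LemInductive} with $N=N_n$. It produces $u_n$, $\Psi_n$ and $\beta_{n+1}=\Psi_n\beta_n\Psi_n^{-1}$.

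\begin{lemma}\label{LemIterate}
If $N_0$ is large and $d_r(\alpha,\beta)$ is small enough in terms of $N_0$, the construction continues for all $n$, and
$$\|c_n\|_0\le N_n^{-1},\qquad1+\|c_n\|_r\le N_n^7,\qquad\|u_n\|_1\ll N_n^{-0.9}.$$
\end{lemma}

\begin{proof}
The first two bounds hold for $n=0$. Assume them for $n$. By interpolation,
$$\|c_n\|_{r_0}\ll N_n^{-1+8r_0/r}=N_n^{-0.9}.$$
So Lemma \ref{LemInductive} applies, and the bound for $u_n$ holds. With $s=r$ that lemma gives
$$\|c_{n+1}\|_0\ll N_n^{-1.75}+N_n^{10-r},\qquad1+\|c_{n+1}\|_r\ll N_n^{10}.$$
For large $N_0$ these quantities are at most $N_n^{-1.5}=N_{n+1}^{-1}$ and $N_n^{10.5}=N_{n+1}^7$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
By Lemma \ref{LemIterate}, the compositions $\Psi_n\circ\dots\circ\Psi_0$ converge in $C^1$ to a map $\Psi$ whose $C^1$ distance from the identity is $\ll N_0^{-0.9}$. So $\Psi$ is a diffeomorphism, and $\Psi\beta\Psi^{-1}=\alpha$ because $\|c_n\|_0\to0$. We may let $N_0\to\infty$ as $d_r(\alpha,\beta)\to0$.

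It remains to prove smoothness. Fix $s\ge3$. Since $\prod_{i<n}N_i\le N_n^2$, Lemma \ref{LemInductive} gives
$$1+\|c_n\|_s\le C_s^nN_n^6(1+\|c_0\|_s)\le C_{s,\beta}N_n^7 .$$
Interpolate between this bound, at the order $16s$, and $\|c_n\|_0\le N_n^{-1}$. We get $\|c_n\|_s\le C'_{s,\beta}N_n^{-1/2}$ for every $s$. As $\|u_n\|_s\ll_s\|c_n\|_{s+3}$, the series $\sum\|u_n\|_s$ converges for every $s$. So the compositions converge in $C^\infty$, and $\Psi$ is a smooth conjugacy.
\end{proof}

\end{document}
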